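\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.25in]{geometry}
\usepackage[parfill]{parskip}
\usepackage{enumitem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Area}{\mathrm{Area}}
\newcommand{\Per}{\mathrm{Per}}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}

\begin{document}

\title[Homological percolation in high dimensions]{Homological percolation in high dimensions: the threshold $i/d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We locate the transition in $i$-dimensional plaquette percolation on the $d$-dimensional torus, up to an error that vanishes as $d\to\infty$. Duncan, Kahle, and Schweinhart showed that giant cycles appear at $p=1/2$ when $d=2i$ and the coefficients lie in a field of characteristic other than two. We show that for every $i$ they appear at
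\[p=\frac id+O\Big(\frac{\sqrt{m\log^5 d}+\log^5 d}{d}\Big),\qquad m=\min(i,d-i).\]
This holds for all coefficient groups at once, including $\Z$ and $\Z/2\Z$. Outside this window, the exceptional probabilities are exponentially small in $N^i$ and $N^{d-i}$, where $N$ is the side length. These orders are optimal.

On $\Z^d$ we prove an area law below the same window and a perimeter law above it.
\end{abstract}

\maketitle

\section{Introduction}

The critical probability of bond percolation on $\Z^d$ is not known exactly for $d\ge3$, but it is asymptotic to $1/(2d)$ as $d\to\infty$~\cite{Kesten}. This paper answers the corresponding asymptotic question when paths are replaced by surfaces of high dimension and codimension.

In \emph{$i$-dimensional plaquette percolation}, each $i$-cell of a cubical complex is declared open with probability $p$, independently. The open cells and the full $(i-1)$-skeleton form a random complex $P$. Aizenman, Chayes, Chayes, Fr\"ohlich, and Russo~\cite{ACCFR} introduced the model as a caricature of lattice gauge theory. They studied the probability that a large loop in $\Z^3$ bounds a surface in $P$. By their work and that of Grimmett and Marstrand~\cite{GM}, this probability passes from an area law to a perimeter law at a single value of $p$. They also raised the question of an intermediate phase in higher dimensions, singling out the self-dual case $d=2i$.

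On the torus $\T^d_N=\Z^d/(N\Z)^d$ there is a homological form of the problem, due to Bobrowski and Skraba~\cite{BS}. Let $\phi_*:H_i(P)\to H_i(\T^d_N)$ be induced by inclusion, and call a cycle \emph{giant} if its image is nonzero. Duncan, Kahle, and Schweinhart~\cite{DKS} proved that, over a field of characteristic other than two, $\phi_*$ changes from zero to surjective at a sharp threshold function $\lambda(N)$. Their main theorem is that $\lambda(N)\to1/2$ when $d=2i$. They identified the limit in terms of bond percolation when $i=1$ or $i=d-1$. They conjectured that the limit always exists, and asked whether the hypothesis on the characteristic is needed.

The self-dual theorem has since been extended to the plaquette random-cluster model~\cite{DS1} and to Voronoi percolation~\cite{SS}. The area law transition is sharp in codimension one~\cite{DS2}, and other notions of percolation for plaquettes are compared in~\cite{KBS}. For $2\le i\le d-2$, however, we know of no estimate of $\lambda(N)$ beyond what follows from path counting, duality, and monotonicity. For example, when $i=d/4$ these place it between a quantity of order $1/d$ and $1/2$. In characteristic two they give only bounds of order $1/d$ away from $0$ and $1$, even when $d=2i$. Likewise, in this range of $i$ the area and perimeter laws appear to be known only for $p$ near $0$ and near $1$. See~\cite{DS3} for the status of the parallel conjectures in Potts lattice gauge theory.

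\subsection{Main results}

Let $d\ge2$ and $1\le i\le d-1$. Set
\begin{equation}\label{eq:delta}
m=\min(i,d-i),\qquad u=\sqrt{m\log^5d}+\log^5d,\qquad \delta=\delta(i,d)=\frac{C_*u}{d},
\end{equation}
where $C_*$ is a sufficiently large absolute constant. Our first result shows that the value $1/2$ in the self-dual theorem is the special case $d=2i$ of a general law.

\begin{Theorem}\label{thm:main}
The following hold for all $N\ge N_0(d)$.
\begin{enumerate}[label=(\alph*)]
\item If $p\le i/d-\delta$, then with probability at least $1-\exp(-N^i/2d)$ the map $\phi_*:H_i(P;G)\to H_i(\T^d_N;G)$ is zero for every abelian group $G$.
\item If $p\ge i/d+\delta$, then with probability at least $1-\exp(-N^{d-i}/2d)$ it is surjective for every abelian group $G$.
\end{enumerate}
\end{Theorem}

The powers of $N$ cannot be improved. A given flat $i$-torus is open with probability $p^{N^i}$, and the plaquettes crossing a given dual $(d-i)$-torus are all closed with probability $(1-p)^{N^{d-i}}$. By comparison, the sharp threshold argument of~\cite{DKS} bounds the exceptional probabilities by a negative power of $N$.

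Fix a field, and let $\lambda(N)$ be the value of $p$ at which $\phi_*\ne0$ has probability $1/2$. Following~\cite{DKS}, write $q_c(i,d)$ and $p_c(i,d)$ for the lower and upper limits of $\lambda(N)$.

\begin{Corollary}\label{cor:main}
Over every field,
\[\frac id-\delta\le q_c(i,d)\le p_c(i,d)\le\frac id+\delta.\]
In particular, both are $i/d+O(d^{-1/2}\log^{5/2}d)$ uniformly in $i$, and both are $(1+o(1))\,i/d$ when $i/\log^5d\to\infty$.
\end{Corollary}

The same window governs the question of~\cite{ACCFR}. Let $r=[0,n_1]\times\dots\times[0,n_i]\times\{0\}^{d-i}$ be a box in $\Z^d$ and let $\gamma=\partial r$. Write $\Area(\gamma)$ for the number of $i$-cells of $r$ and $\Per(\gamma)$ for the number of $(i-1)$-cells of $\gamma$.

\begin{Theorem}\label{thm:area}
There is a constant $C_d$ such that the following hold for plaquette percolation on $\Z^d$, whenever $n_1,\dots,n_i\ge2d^3$.
\begin{enumerate}[label=(\alph*)]
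\item If $p\le i/d-\delta$, then $\gamma$ is null-homologous in $P$ over some field with probability at most $C_d\exp(-\Area(\gamma)/d)$.
\item If $p\ge i/d+\delta$, then $\gamma$ is null-homologous in $P$ over $\Z$ with probability at least $\exp(-C_d\Per(\gamma))$.
\end{enumerate}
\end{Theorem}

So any intermediate phase has width at most $2\delta$. The same is true of any oscillation of $\lambda(N)$ and of any dependence of the threshold on the coefficients.

We do not prove that these widths are zero. For fixed $d$, the convergence of $\lambda(N)$ and the exact value $1/2$ in characteristic two remain open. Our bounds are informative only when $d$ is large. For $d=2i$ and a field of characteristic other than two, the theorem of~\cite{DKS} gives a more precise location than ours.

\subsection{Probabilistic tools}

We write $\PP_p$ for the Bernoulli product measure. We use Harris's inequality~\cite{Harris}, which says that increasing events are positively correlated, and the Chernoff bounds for binomial variables. We also use the fact that a graph of maximum degree $\Delta$ has at most $(e\Delta)^s$ connected sets of $s$ vertices containing a given vertex.

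The next lemma is a form of the comparison inequality for random-cluster measures~\cite[Chapter 3]{Grimmett}.

\begin{Lemma}\label{lem:tilt}
Let $f$ be a function on the subsets of a finite set, and suppose that adding one element increases $f$ by an amount in $[0,1]$. Let $0<p<p'<1$ and $\theta>0$ satisfy $e^{\theta}p/(1-p)\le p'/(1-p')$. Then for all $t$,
\[\PP_p(f\ge t)\le\exp\big(-\theta(t-\E_{p'}f)\big).\]
\end{Lemma}

\begin{proof}
For $0\le s\le\theta$, let $\mu_s$ have density proportional to $e^{sf}$ with respect to $\PP_p$. Given the other coordinates, the odds under $\mu_s$ that an element is present are at most $e^sp/(1-p)$. Revealing the elements one at a time shows that $\PP_{p'}$ stochastically dominates $\mu_s$. Hence $\frac{d}{ds}\log\E_pe^{sf}=\mu_s(f)\le\E_{p'}f$. Integrate and apply Markov's inequality.
\end{proof}

\subsection{Definitions and notation}

The letters $C$ and $c$ denote positive absolute constants, and $C_d$ denotes a constant depending only on $d$. Their values may change between occurrences. Logarithms are natural. For homology we refer to~\cite{Hatcher}.

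A \emph{plaquette} is an $i$-cell $(x,I)=x+[0,1]^I$, where $x$ is a vertex and $I\subset[d]=\{1,\dots,d\}$ has $i$ elements. Two plaquettes are \emph{adjacent} if they share an $(i-1)$-face. Distances and connectedness refer to this graph. Every $(i-1)$-cell lies in at most $2d$ plaquettes, two plaquettes share at most one such cell, and a ball of radius $s$ contains at most $(d+1)^{2s}$ plaquettes. Tori are always taken with $N\ge d^6$.

The \emph{dual complex} is the translate of the lattice by $(\frac12,\dots,\frac12)$. Each plaquette crosses one dual $(d-i)$-cell, which is open exactly when the plaquette is closed. This gives $(d-i)$-dimensional plaquette percolation with parameter $1-p$. With suitable orientations, the correspondence identifies chains on either complex with cochains on the other, and boundaries with coboundaries. Note that $\delta(i,d)=\delta(d-i,d)$.

We also use the simplex on a finite ordered set $U$. Over a field $\F$, an \emph{$a$-chain} in this simplex is a linear combination of symbols $e_\sigma$, indexed by the $a$-element subsets of $U$. The boundary is the usual augmented one, $\partial e_\sigma=\sum_{x\in\sigma}\pm e_{\sigma\setminus x}$, with $\partial e_\varnothing=0$. Thus $a$ counts vertices rather than dimension.

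If $Z$ is a finite family of plaquettes, or of $a$-sets, let $\beta(Z)$ be the dimension of the space of cycles over $\F$ supported in $Z$. Let $K(Z)$ be the union of the supports of these cycles. Adding an element $\sigma$ to $Z$ increases $\beta$ by one if $\sigma\in K(Z\cup\{\sigma\})$, and leaves it unchanged otherwise. Also,
\[\beta(Z)=\beta(K(Z))\le|K(Z)|.\]
We write $\beta_\ell$ when $\F=\F_\ell$ for a prime $\ell$.

\subsection{Proof sketch}

The plaquettes $(x,I)$ with a given lowest corner $x$ may be viewed as the $i$-subsets of $[d]$. The boundary matrix of this simplex has rank $\binom{d-1}{i-1}=\frac id\binom di$, which is where $i/d$ comes from. In Section~\ref{sec:topological} we show that the dimension of a space of cycles in the lattice is bounded by the sum of the corresponding dimensions in these simplices.

In Sections~\ref{sec:recursion} and~\ref{sec:simplex} we prove that, below $i/d$, very few faces of a random subcomplex of the simplex lie in cycles. The main step is a self-similar inequality (Proposition~\ref{prop:key}). We cut the simplex into much smaller ones. Within each piece, the faces that lie in cycles of the whole complex look like an independent random set of reduced density, and such a set carries almost no cycles. The error in this approximation telescopes when the number of vertices is varied.

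In Section~\ref{sec:sheets} we pass from few cycles to no large cycles. A large cycle is contained in one of a small number of sets, each of which carries a space of cycles of small dimension. There are then so few candidates that closing a few more plaquettes destroys them all. Sections~\ref{sec:giant} and~\ref{sec:area} deduce the main theorems, using duality for the upper bounds.

Several ideas come from earlier work.
\begin{itemize}
\item The function $h$ of Section~\ref{sec:recursion} is the EXIT function of coding theory, which Kudekar et al.~\cite{KKMPSU} used to show that symmetric codes achieve erasure capacity. It also measures the shadow in Linial and Peled's study of random complexes of fixed dimension~\cite{LP}.
\item Comparing nested codes of nearly equal rate is an idea of Reeves and Pfister~\cite{RP}. Abbe and Sandon~\cite{AS} amplified weak error bounds using many subcodes.
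\item The passage from few cycles to none is analogous to the passage from bit error to block error studied by Pfister, Sprumont, and Z\'emor~\cite{PSZ}. Our covering lemma is a simple instance of Sapozhenko's method~\cite{Sap}.
\item We limit the number of relevant primes by the order of a torsion group, as in~\cite{HKP}.
\end{itemize}

\section{Topological Results}\label{sec:topological}

The results of this section are deterministic. We begin with two ways to obtain cycles in a smaller simplex.

\begin{Lemma}\label{lem:split}
Let $Z$ be a family of $a$-subsets of $U$.
\begin{enumerate}[label=(\alph*)]
\item If $R\subset\sigma\in K(Z)$, then $\sigma\setminus R\in K(Z')$, where $Z'=\{\tau\setminus R:R\subset\tau\in Z\}$ is a family in the simplex on $U\setminus R$.
\item Let $J\subset U$. For $Q\subset U\setminus J$, let $Z^Q=\{R\subset J:R\cup Q\in Z\}$, a family in the simplex on $J$. Then $\beta(Z)\le\sum_Q\beta(Z^Q)$.
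\end{enumerate}
\end{Lemma}

\begin{proof}
We use exterior product notation. For (a), write a cycle as $z=e_R\wedge z'+z''$, where $z'$ is a chain on $U\setminus R$ and no set in the support of $z''$ contains $R$. The part of $\partial z$ on sets containing $R$ is $\pm e_R\wedge\partial z'$. So $z'$ is a cycle.

For (b), write $z=\sum_Qz_Q\wedge e_Q$, with $z_Q$ a chain on $J$. The coefficient of $e_Q$ in $\partial z$ is $\partial z_Q+\sum_{x\notin J\cup Q}\pm z_{Q\cup x}$. List the sets $Q$ in order of decreasing size. If $z$ is a cycle and $z_{Q'}=0$ for every $Q'$ preceding $Q$, then $z_Q$ is a cycle. The cycle space of $Z$ therefore has a filtration whose successive quotients embed in the cycle spaces of the $Z^Q$.
\end{proof}

For a finite set $Z$ of plaquettes, put $Z_x=\{I:(x,I)\in Z\}$, a family in the simplex on $[d]$. Define
\[\tilde\beta(Z)=\sum_x\beta(Z_x).\]

\begin{Lemma}\label{lem:corner}
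In $\Z^d$ we have $\beta(Z)\le\tilde\beta(Z)$. In $\T^d_N$ we have $\beta(Z)\le\tilde\beta(Z)+\frac iN|Z|$.
\end{Lemma}

\begin{proof}
For a chain $z$ in $\Z^d$, let $z_x$ be its part with lowest corner $x$, viewed as a chain in the simplex. The part of $\partial z$ with lowest corner $x$ is $-\partial z_x$, plus terms that depend linearly on the chains based at the $d$ lower neighbors of $x$. List the vertices by increasing coordinate sum and argue as in Lemma~\ref{lem:split}(b).

On the torus, choose a vertex $y$ and delete from $Z$ all plaquettes $(x,I)$ with $x_j=y_j$ for some $j\in I$. By averaging, some $y$ deletes at most $i|Z|/N$ plaquettes. What remains is isomorphic, together with its faces, to a set of plaquettes in a box of $\Z^d$. Now apply the first statement and the monotonicity of $\tilde\beta$.
\end{proof}

To treat all coefficients together, we use the groups $G_\ell=\Z[1/\ell]/\Z$ for primes $\ell$. The group $G_\ell$ contains a copy of $\F_\ell$, and $\Q/\Z=\bigoplus_\ell G_\ell$. Since $\Q/\Z$ is divisible and has elements of every finite order,
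\begin{equation}\label{eq:separate}
\parbox{0.8\textwidth}{every nonzero element of an abelian group has nonzero image under some homomorphism to some $G_\ell$.}
\end{equation}

\begin{Lemma}\label{lem:count}
Let $Y$ be a finite set of plaquettes and $\Gamma$ a finite set of $(i-1)$-cells. Suppose that $\beta_\ell(Y)+|\Gamma|\le t$ for every prime $\ell$. Consider all chains on $Y$, with coefficients in any $G_\ell$, whose boundary is supported in $\Gamma$. The number of distinct supports of such chains is at most
\[(1+d|Y|)\sum_{s\le t}\binom{|Y|}{s}.\]
\end{Lemma}

\begin{proof}
Let $H$ be the abelian group with generators $Y$ and one relation $\sum_\sigma[\partial\sigma:\tau]\,\sigma=0$ for each $(i-1)$-cell $\tau\notin\Gamma$. The chains in question are the homomorphisms $z:H\to G_\ell$. Similarly, $\mathrm{Hom}(H,\F_\ell)$ is the space of $\F_\ell$-chains on $Y$ with boundary in $\Gamma$, so it has dimension at most $t$.

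By Nakayama's lemma, the localization $H_{(\ell)}$ is generated by at most $t$ elements. The same is true of each of its submodules, because $\Z_{(\ell)}$ is a principal ideal domain. Let $Y_0\subset Y$ be the zero set of $z$. By Nakayama's lemma again, some $S\subset Y_0$ with $|S|\le t$ generates the same submodule of $H_{(\ell)}$ as $Y_0$. As $G_\ell$ has no torsion of order prime to $\ell$,
\[Y_0=\{\sigma\in Y:\text{the image of $\sigma$ in $H/\langle S\rangle$ has finite order prime to $\ell$}\}.\]

For fixed $S$, this set is the same for all $\ell$ not dividing the order of the torsion subgroup of $H/\langle S\rangle$. That order divides a nonzero minor of the relation matrix. Each generator occurs in at most $2i$ relations, with coefficient $\pm1$, so by Hadamard's inequality the order is at most $(2i)^{|Y|/2}$. It therefore has at most $d|Y|$ prime factors, and each $S$ gives rise to at most $1+d|Y|$ zero sets.
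\end{proof}

\section{A Self-Similar Inequality}\label{sec:recursion}

Fix a field and integers $a\ge1$ and $b\ge0$. In this section and the next we write $D=a+b$ and $\alpha=a/D$. Let $\omega$ contain each $a$-subset of $[D]$ independently with probability $p$. Define
\[h_{a,b}(p)=\PP_p\big(\sigma\in K(\omega\cup\{\sigma\})\big),\qquad\nu_{a,b}(p)=\binom Da^{-1}\E_p\,\beta(\omega).\]
By symmetry, $h_{a,b}$ does not depend on the $a$-set $\sigma$. The event defining it is independent of whether $\sigma\in\omega$, so $\PP_p(\sigma\in K(\omega))=p\,h_{a,b}(p)$.

\begin{Lemma}\label{lem:basic}
\leavevmode
\begin{enumerate}[label=(\alph*)]
\item $h_{a,b}(p)$ is nondecreasing in $p$ and in $b$, and nonincreasing in $a$.
\item $\nu_{a,b}(p)=\int_0^ph_{a,b}$ and $\nu_{a,b}(p)\ge p-\alpha$. In particular, for $p\le q$,
\[(q-p)\,h_{a,b}(p)\le\nu_{a,b}(q)\le q\,h_{a,b}(q).\]
\item If $b\ge1$, then $h_{a,b}(p)+h_{b,a}(1-p)=1$.
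\item If $p\le0.62\alpha$, then $h_{a,b}(p)\le0.95$.
\end{enumerate}
\end{Lemma}

\begin{proof}
In (a), monotonicity in $p$ is clear. Monotonicity in $b$ holds because a cycle in a subsimplex is a cycle, and monotonicity in $a$ follows from Lemma~\ref{lem:split}(a).

For (b), differentiating $\E_p\beta(\omega)$ one coordinate at a time gives $\nu_{a,b}'=h_{a,b}$. The lower bound holds because the full boundary matrix has rank $\binom{D-1}{a-1}=\alpha\binom Da$.

For (c), $\sigma\notin K(\omega\cup\{\sigma\})$ if and only if some coboundary is nonzero at $\sigma$ and vanishes on $\omega\setminus\{\sigma\}$. In the simplex, coboundaries and cocycles coincide. Taking complements in $[D]$, with signs, turns cocycles on $a$-sets into cycles on $b$-sets. The complements of the sets outside $\omega$ form a random family with parameter $1-p$.

For (d), call $\sigma\in\omega$ a \emph{pivot} if, with $x=\min\sigma$, none of the sets $(\sigma\setminus x)\cup y$ with $y<x$ is in $\omega$. No nonzero cycle is supported on pivots. Indeed, if $\sigma$ has the largest sum of elements in its support, then the boundary is nonzero at $\sigma\setminus x$.

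For a uniformly random $\sigma$, the probability that $\min\sigma>s$ is at most $(1-\alpha)^s$. So the normalized expected rank $g(p)=p-\nu_{a,b}(p)$ satisfies
\[g(p)\ge p\sum_{s\ge0}\alpha(1-\alpha)^s(1-p)^s\ge\frac{p\alpha}{p+\alpha}.\]
Since $g(1)=\alpha$, it follows that $g(\min(4\alpha,1))\ge0.8\alpha$. The function $g$ is concave, $g'=1-h_{a,b}$, and $g(p)\le p$. Hence
\[1-h_{a,b}(0.62\alpha)\ge\frac{0.8-0.62}{4-0.62}>0.05.\qedhere\]
\end{proof}

We measure the scarcity of cycles well below $\alpha$ by
\[\varepsilon(x)=\sup\frac{\nu_{a,b}(p)}{p},\]
where the supremum is over all fields, all $a\ge x$ and $b\ge0$, and all $0<p\le0.6\,a/(a+b)$. This is a nonincreasing function of $x>0$ with values in $[0,1]$. Put
\[\eta(\kappa)=\varepsilon(\kappa/2)+3e^{-c_0\kappa},\]
where $c_0$ is a small absolute constant fixed in the next proof.

\begin{Proposition}\label{prop:key}
Let $\kappa$ and $W$ be positive integers with $2\kappa<a$ and $W\le D/500$. Write $h^*=h_{a-2\kappa,\,b+W}(p)$. If $p\,h^*\le0.59\alpha$, then
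\[\nu_{a,b}(p)\le\Big(\eta(\kappa)+\frac{\kappa(b+W)}{aW}\Big)\,p\,h^*.\]
\end{Proposition}

\begin{proof}
Fix $1\le t\le W$. Let $|U|=a+b+t$, and let $\omega$ be a random family of $a$-subsets of $U$ with parameter $p$. Independently, let $J$ contain each element of $U$ with probability $\rho=\kappa/a$.

Write each $a$-set as $\sigma=R\cup Q$, with $R\subset J$ and $Q\subset U\setminus J$. The sets with a given $Q$ form a \emph{block}. It has $\binom{j+k}{j}$ members, where $j=a-|Q|$ and $k=|J|-j$. For the block of any fixed $\sigma$, the variables $j$ and $k$ are independent with laws $\mathrm{Bin}(a,\rho)$ and $\mathrm{Bin}(b+t,\rho)$. Call a block \emph{typical} if
\[0.999\kappa\le j\le2\kappa\qquad\text{and}\qquad k\le\rho(b+D/200).\]
We have $\E j=\kappa$, $\E k\le\rho(b+D/500)$, and $\rho D\ge\kappa$. By the Chernoff bounds, the block of $\sigma$ is atypical with probability at most $3e^{-c_0\kappa}$ for an absolute $c_0>0$. In a typical block,
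\begin{equation}\label{eq:rate}
\frac{j}{j+k}\ge\frac{0.999a}{0.999a+b+D/200}\ge0.99\alpha.
\end{equation}

By Lemma~\ref{lem:split}(b),
\begin{equation}\label{eq:blocks}
\beta(\omega)=\beta(K(\omega))\le\sum_Q\beta\big(K(\omega)^Q\big).
\end{equation}
Condition on $J$. In an atypical block we bound $\beta$ by cardinality, so its expected contribution is at most $\binom{j+k}{j}p\,h^*$.

Now fix a typical block. For each of its members $\sigma=R\cup Q$, define two events:
\begin{align*}
E^+_R&:\quad Q\in K\big(\{Q\}\cup\{Q'\subset U\setminus R:R\cup Q'\in\omega\}\big),\\
E^-_R&:\quad Q\in K\big(\{Q\}\cup\{Q'\subset U\setminus J:R\cup Q'\in\omega\}\big).
\end{align*}
Their probabilities are $h_{a-j,b+t}(p)$ and $h_{a-j,b+t-k}(p)$, and both are independent of whether $\sigma\in\omega$. Clearly $E^-_R\subset E^+_R$. By Lemma~\ref{lem:split}(a), $\sigma\in K(\omega)$ implies $E^+_R$.

The event $\{\sigma\in\omega\}\cap E^-_R$ depends only on sets whose intersection with $J$ is exactly $R$. These events are therefore independent as $R$ varies. So the $R$ for which they occur form a random family $\omega^-$ in the simplex on $J$, with parameter
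\[q=p\,h_{a-j,b+t-k}(p)\le p\,h^*\le0.59\alpha\le0.6\,\frac j{j+k},\]
by~\eqref{eq:rate}. Hence $\E\beta(\omega^-)\le\binom{j+k}j\varepsilon(\kappa/2)\,p\,h^*$. If $R\in K(\omega)^Q\setminus\omega^-$, then $\sigma\in\omega$ and $E^+_R\setminus E^-_R$ occurs. Each such $R$ adds at most one to $\beta$. The expected contribution of the block to~\eqref{eq:blocks} is thus at most
\[\binom{j+k}j\Big(\varepsilon(\kappa/2)\,p\,h^*+p\big(h_{a-j,b+t}(p)-h_{a-j,b+t-k}(p)\big)\Big).\]

Sum over the blocks and average over $J$. Since $\nu_{a,b}\le\nu_{a,b+t}$, we obtain
\begin{equation}\label{eq:onet}
\nu_{a,b}(p)\le\eta(\kappa)\,p\,h^*+p\,\E\Big[\mathbf 1_{j\le2\kappa}\big(g_j(b+t)-g_j(b+t-k)\big)\Big].
\end{equation}
Here $g_j(s)=h_{a-j,s}(p)$ for $s\ge0$, and $g_j(s)=0$ for $s<0$. As $g_j$ is nondecreasing, we may replace $k$ by a $\mathrm{Bin}(b+W,\rho)$ variable $k^*$, independent of $j$. Its law does not depend on $t$. For $j\le2\kappa$,
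\[\sum_{t=1}^W\big(g_j(b+t)-g_j(b+t-k^*)\big)=\sum_{s=0}^{k^*-1}\big(g_j(b+W-s)-g_j(b-s)\big)\le k^*h^*.\]
Averaging~\eqref{eq:onet} over $t$ and using $\E k^*=\kappa(b+W)/a$ completes the proof.
\end{proof}

Because $h$ is the derivative of $\nu$, the proposition acts as a differential inequality. Iterating it gives exponential decay.

\begin{Corollary}\label{cor:iterate}
Let $\kappa,W,L$ be positive integers with $2\kappa L\le a/1000$ and $WL\le D/1000$. Put
\[A=a-2\kappa L,\qquad B=b+WL,\qquad s=\eta(\kappa)+\frac{\kappa B}{AW}.\]
If $p\,h_{A,B}(p)\le0.58\alpha$ and $3Ls<1$, then $h_{a,b}\big((1-3Ls)p\big)\le3^{-L}$.
\end{Corollary}

\begin{proof}
We may assume $p>0$. For $0\le n\le L$, let $a_n=a-2\kappa n$, $b_n=b+Wn$, and $p_n=(1-3s)^{L-n}p$. Then $a_n+b_n\ge0.999D$ and $a_n/(a_n+b_n)\ge0.998\alpha$. By monotonicity, Proposition~\ref{prop:key} applies to $(a_n,b_n)$ at $p_{n+1}$ for each $n<L$. Together with Lemma~\ref{lem:basic}(b), it gives
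\[h_{a_n,b_n}(p_n)\le\frac{\nu_{a_n,b_n}(p_{n+1})}{3s\,p_{n+1}}\le\frac13\,h_{a_{n+1},b_{n+1}}(p_{n+1}).\]
So $h_{a,b}(p_0)\le3^{-L}$, and $p_0\ge(1-3Ls)p$.
\end{proof}

\section{The Threshold in the Simplex}\label{sec:simplex}

The goal of this section is the following estimate, in the notation of~\eqref{eq:delta}.

\begin{Theorem}\label{thm:simplex}
There is an absolute constant $C_0$ such that, over every field,
\[h_{i,d-i}(p)\le d^{-5}\qquad\text{whenever}\qquad0\le p\le\frac{i-C_0u}{d}.\]
\end{Theorem}

First we show that $\eta$ decays quickly, by feeding Proposition~\ref{prop:key} into itself.

\begin{Lemma}\label{lem:eta}
For every integer $S\ge2$ there is a positive integer $\kappa\le C\log^3S$ with $\eta(\kappa)\le1/S$.
\end{Lemma}

\begin{proof}
We begin by showing that $\varepsilon_\infty=\lim_{x\to\infty}\varepsilon(x)$ is zero. Let $a\ge1000\kappa$, $p\le0.6\alpha$, and $W=\lfloor D/500\rfloor$. Then $(a-2\kappa)/(D-2\kappa+W)\ge0.99\alpha$, so $h^*\le0.95$ by Lemma~\ref{lem:basic}(d). In particular $p\,h^*\le0.57\alpha$, and Proposition~\ref{prop:key} gives
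\[\nu_{a,b}(p)/p\le0.95\big(\eta(\kappa)+C\kappa/a\big).\]
Letting $a\to\infty$ and then $\kappa\to\infty$ yields $\varepsilon_\infty\le0.95\,\varepsilon_\infty$. So $\varepsilon_\infty=0$, and there is a least positive integer $\kappa_S$ with $\eta(\kappa_S)\le1/S$.

Next, let $L\ge1$, $\kappa=\kappa_{400L}$, and $a\ge10^6\kappa L^2$. Apply Corollary~\ref{cor:iterate} with $W=\lfloor D/1000L\rfloor$ and $p=0.61\alpha$. Since $A/(A+B)\ge0.998\alpha$, Lemma~\ref{lem:basic}(d) gives $p\,h_{A,B}(p)\le0.58\alpha$. Moreover,
\[s\le\frac1{400L}+\frac{2100\,\kappa L}{a}\le\frac{0.005}L,\]
so $(1-3Ls)p\ge0.6\alpha$. Hence $h_{a,b}(0.6\alpha)\le3^{-L}$, and by Lemma~\ref{lem:basic}(b),
\[\varepsilon\big(10^6L^2\kappa_{400L}\big)\le3^{-L}.\]

Taking $L=\lceil\log2S\rceil$, we conclude that $\kappa_S\le CL^2\kappa_{400L}$. For all large $S$ we have $400L<S$ and $CL^2\log^3(400L)\le\log^3S$. The lemma follows by induction on $S$.
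\end{proof}

Next we locate the point at which $h$ crosses $1/2$.

\begin{Lemma}\label{lem:half}
Let $a,b\ge1$, let $\kappa$ be a positive integer with $\eta(\kappa)\le1/D$, and let $w\ge10^5\big(\sqrt{\kappa\min(a,b)}+\kappa\big)$ be an integer. Then for $p\in[0,1]$,
\[\begin{cases}h_{a,b}(p)\ge1/2&\text{if }p\ge(a+4w)/D,\\ h_{a,b}(p)\le1/2&\text{if }p\le(a-4w)/D.\end{cases}\]
\end{Lemma}

\begin{proof}
By Lemma~\ref{lem:basic}(c) it is enough to prove the first statement. Suppose that $(a+4w)/D\le p\le1$ and $h_{a,b}(p)<1/2$. Set
\[a'=a+w,\qquad W=\Big\lfloor\frac{wD}{1000a'}\Big\rfloor,\qquad b'=b-w-W,\qquad\alpha'=\frac{a'}{D-W}.\]
As $w\le a'\le D$, we have $wD/2000a'\le W\le D/1000$. Also
\[\frac wD\le\alpha'\le\frac{a'}D\Big(1+\frac{2W}D\Big)\le\frac{a+2w}D<1,\]
so $b'>0$.

Let $q=\alpha'+w/10D$. Then $q\le p$ and $q\le1.1\alpha'\le2a'/D$. By monotonicity, $h_{a'-2\kappa,b'+W}(q)\le h_{a,b}(p)<1/2$. So Proposition~\ref{prop:key} applies to $(a',b')$ at $q$. With Lemma~\ref{lem:basic}(b), it gives
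\[\frac w{10D}\le\nu_{a',b'}(q)\le\eta(\kappa)+\frac{\kappa bq}{a'W}\le\frac1D+\frac{4000\,\kappa}{wD}\cdot\frac{a'b}D.\]
Since $a'b/D\le\min(a,b)+w$, it follows that
\[\frac w{10}\le1+\frac{4000\,\kappa\min(a,b)}w+4000\,\kappa.\]
This contradicts the lower bound on $w$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:simplex}]
Let $a=i$ and $b=d-i$, so $D=d$. Let $L=\lceil5\log d\rceil$, and use Lemma~\ref{lem:eta} to choose $\kappa\le C\log^3d$ with $\eta(\kappa)\le d^{-2}$. Note that $\kappa L^2\le C\log^5d$. So if $w=\lceil C_1u\rceil$ for a large absolute constant $C_1$, then
\begin{equation}\label{eq:w}
w\ge3L+\frac{12\kappa L^2(m+w)}w\qquad\text{and}\qquad w\ge10^5\big(\sqrt{\kappa(m+2w)}+\kappa\big).
\end{equation}
Choose $C_0$ with $C_0u>1000w$. There is nothing to prove unless $w\le a/1000$, so assume this.

Let $W=\lfloor wd/aL\rfloor\ge wd/2aL$, and define $A$, $B$, and $s$ as in Corollary~\ref{cor:iterate}. We have $2\kappa L\le w\le a/1000$ and $WL\le wd/a\le d/1000$. Consequently
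\[\frac d2\le A+B\le2d,\qquad\frac A{A+B}\ge\frac{a-2w}d,\qquad\min(A,B)\le m+2w.\]
For the last inequality, use $A\le m$ if $a\le d/2$, and $B\le m+2w$ otherwise. By~\eqref{eq:w}, Lemma~\ref{lem:half} applies to $(A,B)$. It shows that $h_{A,B}(q)\le1/2$ at $q=(a-10w)/d$.

Since $aB/d\le m+w$, the first part of~\eqref{eq:w} gives
\[3Ls\alpha\le\frac{3L}{d^2}+\frac{12\kappa L^2}{wd}\cdot\frac{aB}d\le\frac wd.\]
In particular $3Ls<1$ and $(1-3Ls)q\ge(a-11w)/d$. Corollary~\ref{cor:iterate} now yields $h_{a,b}\big((a-11w)/d\big)\le3^{-L}\le d^{-5}$.
\end{proof}

\section{Sheets}\label{sec:sheets}

We return to plaquette percolation on $\Z^d$ or $\T^d_N$. The following notion includes giant cycles, surfaces spanning large loops, and suitable pieces of infinite cycles.

\begin{Definition}
A \emph{sheet} is a finite, nonempty, connected set $Z$ of plaquettes that is the support of a chain, with coefficients in some $G_\ell$, whose boundary is nonzero on at most $|Z|/d^2$ cells. It is \emph{open} if all of its plaquettes are open.
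\end{Definition}

\begin{Theorem}\label{thm:sheets}
If $p\le i/d-\delta$, then for every plaquette $\sigma$ and every $n>0$,
\[\PP_p(\text{$\sigma$ lies in an open sheet of size at least $n$})\le C_d\,e^{-n/d}.\]
\end{Theorem}

Sheets are locally thick, and this allows them to be covered economically.

\begin{Lemma}\label{lem:cover}
Fix $\sigma$ and a positive integer $n$, and put $x=n/i$. If there is a sheet of size $n$, then $x\ge1/3$. Moreover, there is a family $\mathcal X$ of at most $e^{Cx\log d}$ sets of plaquettes, each of size at most $M=3(d+1)^4x$, such that every sheet of size $n$ containing $\sigma$ lies in a member of $\mathcal X$.
\end{Lemma}

\begin{proof}
Let $Z\ni\sigma$ be a sheet of size $n$, with chain $z$. Let $R\subset Z$ contain $\sigma$ and be maximal subject to having all pairwise distances at least $3$.

At most $2d\cdot n/d^2\le2x$ plaquettes have a face in the support of $\partial z$. Any other plaquette of $Z$ shares each of its $2i$ faces with another plaquette of $Z$, and so has at least $2i$ neighbors in $Z$. The elements of $R$ have disjoint neighborhoods. Hence $1\le|R|\le2x+n/2i\le3x$.

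By maximality, $Z$ lies in the set $X$ of plaquettes within distance $2$ of $R$, and $|X|\le M$. Since $Z$ is connected, $R$ is connected in the graph joining plaquettes at distance at most $5$. That graph has degree at most $(d+1)^{10}$. So there are at most $e^{Cx\log d}$ choices for $R$, and hence for $X$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sheets}]
It suffices to bound by $C_de^{-x}$ the probability that $\sigma$ lies in an open sheet of size exactly $n$, and then sum over sizes. Take $x\ge1/3$, $\mathcal X$, and $M$ from Lemma~\ref{lem:cover}. Let $w=C_*u/3$, where $C_*\ge3C_0$ will be chosen last, and set
\[p_0=\frac{i-3w}d=\frac id-\delta,\qquad p_1=\frac{i-2w}d,\qquad p_2=\frac{i-w}d.\]
By monotonicity we may take $p=p_0>0$. Then $d>C_*u$, so $d$ exceeds any prescribed absolute constant once $C_*$ is large. Let $\omega_1$ be percolation with parameter $p_1$. Obtain $\omega_0$, with parameter $p_0$, by keeping each plaquette of $\omega_1$ independently with probability $p_0/p_1$.

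We first show that every member of $\mathcal X$ carries few cycles of $\omega_1$. For any configuration $\omega$, any $X\in\mathcal X$, and any vertex $y$, we have $\beta(\omega_y\cap X_y)\le|K(\omega_y)\cap X_y|$. So Theorem~\ref{thm:simplex} gives, for every prime $\ell$,
\[\E_{p_2}\,\tilde\beta_\ell(\omega\cap X)\le d^{-5}M\le x.\]
On $[p_1,p_2]$, the derivative of $\log\frac p{1-p}$ is $\frac1{p(1-p)}\ge\frac d{m+2w}$. Hence Lemma~\ref{lem:tilt} applies to $p_1$ and $p_2$ with
\[\theta=\frac w{m+2w}\in\Big[\frac1d,1\Big].\]

Let $t=C_2x\log d/\theta$, where $C_2\ge3$ is an absolute constant. Call $\omega_1$ \emph{good} if $\tilde\beta_\ell(\omega_1\cap X)\le t$ for all $X\in\mathcal X$ and all primes $\ell$. The simplex on $[d]$ is finite, so as $\ell$ varies there are at most $C_d$ distinct functions $\beta_\ell$ on its families of $i$-sets. Thus there are at most $C_d$ distinct functions $\tilde\beta_\ell$. If $C_2$ is large enough, then
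\[\PP(\omega_1\text{ is not good})\le C_d\,|\mathcal X|\,e^{-\theta(t-x)}\le C_d\,e^{-x}.\]
Fix such a $C_2$. Since $d$ is large, we have $\max(1,x)\le t\le M/3$.

Now condition on a good $\omega_1$. By Lemma~\ref{lem:corner} and $N\ge d^6$,
\[\beta_\ell(\omega_1\cap X)\le t+d^{-5}M\le2t\]
for all $X\in\mathcal X$ and all $\ell$. A sheet of size $n$ in $\omega_1$ that contains $\sigma$ lies in some $X\in\mathcal X$. The boundary of its chain is supported in a set $\Gamma$ of at most $n/d^2\le t$ of the at most $2dM$ faces of $X$. Apply Lemma~\ref{lem:count} to $Y=\omega_1\cap X$, with $3t$ in place of $t$. The number of such sheets is at most
\[|\mathcal X|\Big(\frac{2edM}t\Big)^t(1+dM)\Big(\frac{eM}{3t}\Big)^{3t}\le e^{Ct\log d},\]
where we used $M/t\le3(d+1)^4$.

Each of these sheets survives in $\omega_0$ with probability $(p_0/p_1)^n\le(1-w/i)^n\le e^{-wx}$. On the other hand,
\[Ct\log d=CC_2\,\frac{(m+2w)\log^2d}w\,x\le(w-1)x\]
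if $C_*$ is large, by the definition of $u$. So the conditional probability that some sheet survives is at most $e^{-x}$.
\end{proof}

\section{Giant Cycles}\label{sec:giant}

We prove the following statement about integer cohomology. It implies both parts of Theorem~\ref{thm:main}.

\begin{Proposition}\label{prop:cocycle}
Let $p\le i/d-\delta$ and $N\ge N_0(d)$. With probability at least $1-\exp(-N^i/2d)$, every class in $H^i(\T^d_N;\Z)$ is represented by a cocycle that vanishes on all open plaquettes.
\end{Proposition}

\begin{proof}
By Theorem~\ref{thm:sheets}, there is no open sheet of size at least $N^i$, except with probability at most $C_dN^de^{-N^i/d}$. This is at most $\exp(-N^i/2d)$ for large $N$. Assume that there is no such sheet.

For $I\subset[d]$ with $|I|=i$ and $y\in(\Z/N\Z)^I$, let $c_{I,y}$ be the indicator function of the plaquettes $(x,I)$ with $x|_I=y$. This is the pullback of a generating cocycle under the projection to the $i$-torus in the directions $I$. For fixed $I$, these $N^i$ cocycles are cohomologous and have disjoint supports. The classes of the $c_{I,0}$ form a basis of $H^i(\T^d_N;\Z)$.

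Suppose that $c_{I,0}$ restricts to a nonzero element of $H^i(P;\Z)$. This group is the quotient of the $i$-cochains of $P$ by the coboundaries. So its homomorphisms to $G_\ell$ are exactly the $G_\ell$-cycles supported on open plaquettes. By~\eqref{eq:separate}, one such cycle pairs nontrivially with $c_{I,0}$. Its restrictions to the connected components of its support are also cycles, and one of them pairs nontrivially with $c_{I,0}$, hence with every $c_{I,y}$. That component is an open sheet of size at least $N^i$, a contradiction.

Thus $c_{I,0}$ agrees on $P$ with the coboundary of an $(i-1)$-cochain of $P$. Since $P$ contains the full $(i-1)$-skeleton, we may subtract this coboundary on the whole torus. The result is the required representative.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The homology of the torus is free. So for every abelian group $G$,
\[H_i(\T^d_N;G)\cong\mathrm{Hom}\big(H^i(\T^d_N;\Z),G\big)\cong H_i(\T^d_N;\Z)\otimes G.\]
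On the event of Proposition~\ref{prop:cocycle}, every $G$-cycle of $P$ pairs to zero with all of $H^i(\T^d_N;\Z)$. This proves (a).

If $p\ge i/d+\delta$, then $1-p\le(d-i)/d-\delta$, and the proposition applies to the dual system. An integer $(d-i)$-cocycle of the dual complex that vanishes on its open cells is the same thing as an integer $i$-cycle supported on open plaquettes. So, with probability at least $1-\exp(-N^{d-i}/2d)$, the map $\phi_*$ is surjective over $\Z$. It is then surjective over every $G$, which proves (b).
\end{proof}

Corollary~\ref{cor:main} follows at once.

\section{Area and Perimeter Laws}\label{sec:area}

\begin{proof}[Proof of Theorem~\ref{thm:area}]
For (a), we may assume that $p>0$, which forces $i\ge2$. Suppose that $\gamma=\partial z$ for a finite chain $z$ of open plaquettes over some field. We may pass to the prime field. If that field is $\Q$, we may reduce modulo a prime dividing no denominator. So we can take $z$ to have coefficients in some $\F_\ell\subset G_\ell$.

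Split $z$ according to the connected components of its support. The boundaries of the pieces have disjoint supports, so each is a cycle consisting of some of the cells of $\gamma$. Since $\gamma$ is a sphere of dimension at least one, one piece $z'$ has $\partial z'=\gamma$. The projection of $z'$ to the first $i$ coordinates is a finite $i$-chain in $\Z^i$ with boundary $\gamma$, so it equals $r$. Hence the support $Z$ of $z'$ has at least $\Area(\gamma)$ plaquettes. Also
\[\Per(\gamma)=\sum_{j=1}^i\frac{2\Area(\gamma)}{n_j}\le\frac{|Z|}{d^2},\]
so $Z$ is an open sheet. It contains one of the at most $2d$ plaquettes incident to a fixed cell of $\gamma$. Theorem~\ref{thm:sheets} now gives (a).

For (b), let $\sigma$ be a plaquette of $r$, and let $\rho(\sigma)$ be the $\ell^\infty$ distance from its center to $\gamma$. Let $E_\sigma$ be the event that the dual cell of $\sigma$ lies in no open dual sheet of size at least $\rho(\sigma)$. We claim that $\gamma$ bounds in $P$ over $\Z$ if every $E_\sigma$ occurs.

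Suppose that $\gamma$ does not bound. By~\eqref{eq:separate}, there is an $(i-1)$-cochain $f$ with values in some $G_\ell$ such that $f(\gamma)\ne0$ and $f(\partial\tau)=0$ for every open plaquette $\tau$. Its coboundary is a cocycle, supported on closed plaquettes, that is nonzero on $r$. Equivalently, it is a possibly infinite cycle on open dual cells. Some connected component $y$ of this dual cycle, viewed again as a cocycle, satisfies $y(r)\ne0$. Let $\sigma$ be a plaquette of $r$ in the support of $y$.

If $y$ is finite, then its support is an open dual sheet. The cocycle $y$ vanishes on the boundary of the prism $r\times[0,s]$, taken in coordinate $i+1$. For large $s$ it vanishes on the top of the prism, so its support must meet the sides $\gamma\times[0,s]$. Adjacent dual cells have centers within $\ell^\infty$ distance $1$. So the sheet has size at least $\rho(\sigma)$, and $E_\sigma$ fails.

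If $y$ is infinite, let $Z_s$ be the ball of radius $s$ about the dual cell of $\sigma$, in the adjacency graph of the support of $y$. The restriction of $y$ to $Z_s$ has boundary on at most $2d\,|Z_s\setminus Z_{s-1}|$ cells. Since $|Z_s|$ grows at most polynomially, $|Z_s\setminus Z_{s-1}|\le|Z_s|/2d^3$ for infinitely many $s$. These $Z_s$ are arbitrarily large open dual sheets, and again $E_\sigma$ fails. This proves the claim.

Each $E_\sigma$ is increasing, and it occurs whenever $\sigma$ is open. By Theorem~\ref{thm:sheets} for the dual system, and since $p\ge1/d$,
\[\PP_p(E_\sigma)\ge\max\big(1/d,\;1-C_de^{-\rho(\sigma)/d}\big).\]
Hence $-\log\PP_p(E_\sigma)\le C_de^{-\rho(\sigma)/d}$. For each integer $s\ge0$, at most $\Per(\gamma)$ plaquettes of $r$ have $\rho(\sigma)=s+\frac12$. Harris's inequality now gives
\[\PP_p\Big(\bigcap_\sigma E_\sigma\Big)\ge\exp\Big(-C_d\Per(\gamma)\sum_{s\ge0}e^{-s/d}\Big),\]
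which proves (b).
\end{proof}

\section{Future directions}

\begin{itemize}
\item Can the window be closed for large fixed $d$? For $d=2i$, this would give the exact threshold $1/2$ over $\Z$ and in characteristic two, and would rule out an intermediate phase. We suspect that the transition is discontinuous when $i$ and $d-i$ are large, but we have no proof.

\item How close is the threshold to $i/d$? The factor $\sqrt m$ in~\eqref{eq:delta} comes from balancing two losses in Corollary~\ref{cor:iterate}, and it appears again in Theorem~\ref{thm:sheets}. We do not expect it to be sharp.

\item What happens for fixed $i\ge2$ as $d\to\infty$? The ratio of the threshold to $i/d$ tends to $1/2$ when $i=1$, and to $1$ when $i/\log^5d\to\infty$. For fixed $i$ one might expect a constant of the kind found by Linial and Peled~\cite{LP}.

\item Is there a similar formula for permutohedral site percolation? There a single site contributes cells of many dimensions, so the rank arguments of Section~\ref{sec:recursion} do not apply directly.
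\end{itemize}

\end{document}
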